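\documentclass[12pt]{article}
\usepackage{mathtools,amsfonts,amssymb,amsthm}
\usepackage[height=9.3in,width=6.5in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hv}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\level}{level}

\begin{document}
\title{Counting acyclic orientations and minimal sandpiles\\ in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
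\maketitle

\begin{abstract}
We show that the number of acyclic orientations of any graph with $m$ edges can be approximated within a factor $1\pm\eps$ by a randomized algorithm in time $m^{O(\log m)}\eps^{-2}$. The same holds for the Tutte polynomial $T(x,y)$ of any matroid at every point with $x\ge1$ and $0\le y<1$, and at the dual points. The proof expands the generating function of recurrent sandpiles about the spanning tree point, reads the coefficients as weighted counts of words, and bounds the spectral gap of a resampling chain for these words.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many counting problems on graphs are evaluations of the Tutte polynomial $T(x,y)$, and almost all of these evaluations are \#P-hard \cite{JVW}. For approximate counting, a long-standing gap in the picture is the strip
\begin{equation}\label{eq:strip}
x\ge 1\,,\qquad 0\le y<1\,,
\end{equation}
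which contains the number $T(2,0)$ of acyclic orientations. Whether this number can be approximated efficiently has been asked since the 1990s (see \cite{Welsh,AFW,Bordewich}). The hardness results of Goldberg and Jerrum \cite{GJ08,GJ14}, which cover much of the plane, do not reach the strip.

We give a quasi-polynomial approximation algorithm for the whole strip, with no restriction on the graph. Under standard assumptions this rules out NP-hardness. Our method resembles the one which Sun and Wilson \cite{SW} used to compute the sandpile density of random planar maps. They expand $T(1,y)$ about $y=1$ and count the coefficients by words with marked letters.

\subsection{Matroids and the Tutte polynomial}

Let $M$ be a matroid on a set $E$ of $m$ elements, with rank function $\rk$ and rank $r=\rk E$. Its \textit{Tutte polynomial\/} is
\begin{equation}\label{eq:tutte}
T_M(x,y)=\sum_{A\subset E}(x-1)^{r-\rk A}\,(y-1)^{|A|-\rk A}\,.
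\end{equation}
We use the following standard facts \cite{BO}. The coefficients of $T_M$ are nonnegative integers, their sum is the number of bases, and the degree in $x$ is at most $r$. Each loop contributes a factor $y$, and if there are no loops then $x^r$ occurs with coefficient $1$. The dual matroid satisfies $T_{M^*}(x,y)=T_M(y,x)$.

A \textit{flat\/} is a subset of $E$ which equals its closure, and $\vee$ denotes the closure of a union. A flat $P$ \textit{covers\/} a flat $F$ if $P\supset F$ and $\rk P=\rk F+1$. Let
\[
\C(F):=\{\text{flats covering $F$}\}\,,\qquad \A(F):=\{F\}\cup\C(F)\,.
\]
The sets $P\setminus F$ with $P\in\C(F)$ partition $E\setminus F$.

When $M$ comes from a graph $G$ we write $T_G$ for $T_M$. A flat is then the set of edges lying within the blocks of a partition of the vertices into connected blocks, and a cover is obtained by merging two adjacent blocks. A general matroid is given to the algorithm by an oracle for its rank function.

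\subsection{Orientations and sandpiles}

An orientation of a graph $G$ is \textit{acyclic\/} if it has no directed cycle, and \textit{totally cyclic\/} if every edge lies on a directed cycle. For connected $G$, totally cyclic means strongly connected. These orientations are counted by $T_G(2,0)$ and $T_G(0,2)$ respectively. The regions of a real central hyperplane arrangement are counted by $T_M(2,0)$, where $M$ is the matroid of normal vectors. (See \cite{BO} for these results of Stanley, Las Vergnas and Zaslavsky.)

The left edge of the strip belongs to the abelian sandpile model. For a connected graph with a sink, the \textit{level\/} of a recurrent sandpile $\sigma$ is its number of grains minus $m$, where the sink is regarded as holding as many grains as its degree. Merino \cite{Merino} proved that
\begin{equation}\label{eq:merino}
\sum_{\sigma\text{ recurrent}}y^{\level(\sigma)}=T_G(1,y)\,.
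\end{equation}
Thus for loopless $G$, the number of recurrent sandpiles with the least possible amount of sand is $T_G(1,0)$. No other fact about sandpiles is needed below.

\subsection{Approximation in the strip}

To \textit{$\eps$-approximate\/} a number $Z\ge0$ is to output a random $\widehat Z$ for which $|\widehat Z-Z|\le\eps Z$ with probability at least $3/4$.

\begin{theorem}\label{thm:main}
Fix rational numbers $x\ge1$ and $0\le y<1$. There is a randomized algorithm which, given a matroid $M$ on $m\ge2$ elements and $\eps\in(0,1)$, $\eps$-approximates $T_M(x,y)$ in time
\[
m^{O(\log m)}\,\eps^{-2}\,.
\]
The same is true of $T_M(y,x)$.
\end{theorem}

In particular, none of these evaluations is NP-hard to approximate under randomized polynomial-time reductions, unless every problem in NP has a randomized algorithm with running time $n^{O(\log n)}$.

Theorem~\ref{thm:main} should be compared with the polynomial-time schemes known for $y\ge1$. These include the scheme of Jerrum and Sinclair \cite{JS} for the Ising hyperbola, that of Alon, Frieze and Welsh \cite{AFW} for dense graphs, and that of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} for all matroids when $x,y\ge1$ and $(x-1)(y-1)\le1$. In that region the terms of \eqref{eq:tutte} are nonnegative, whereas in the strip they alternate in sign.

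Earlier results inside the strip restrict the graph. Bordewich \cite{Bordewich} approximated $T_G(2,0)$ for graphs whose girth is at least a large enough multiple of the logarithm of the number of vertices. Patel and Regts \cite{PR} treated graphs of bounded degree when $|(x-1)(y-1)|$ is large in terms of the degree. Bencs and Csikv\'ari \cite{BC} found the exponential growth rate of $T_G(x,y)$ throughout the strip for regular graphs of large girth. A natural approach for general graphs is the exchange walk on bases containing no broken circuit, but Abdolazimi, Lindberg and Oveis Gharan \cite{ALO} showed that this walk can mix exponentially slowly. We know of no earlier subexponential approximation algorithm for the acyclic orientations of general graphs.

\begin{corollary}\label{cor:main}
Each of the following can be $\eps$-approximated in time $m^{O(\log m)}\eps^{-2}$.
\begin{enumerate}
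\item For a graph with $m$ edges, the numbers of acyclic orientations, of totally cyclic orientations, and of recurrent sandpiles of level $0$.
\item The absolute value of any coefficient of the characteristic polynomial of a matroid on $m$ elements, and hence of the chromatic polynomial of a graph.
\item The number of regions of an arrangement of $m$ rational hyperplanes (with an extra factor in the running time that is polynomial in the input size).
\end{enumerate}
Moreover, an acyclic orientation of a loopless graph can be sampled within total variation distance $\eps$ of uniform in time $m^{O(\log m)}\eps^{-O(1)}$.
\end{corollary}

We do not obtain a polynomial running time, so the existence of a fully polynomial scheme for acyclic orientations is not decided here. Remark~\ref{rem:loss} identifies where the logarithm in the exponent comes from.

\bigskip
In Section~\ref{sec:words} we turn the expansion of the Tutte polynomial about $y=1$ into a sum over words with positive weights. Section~\ref{sec:paths} estimates the first letter of a random word. In Section~\ref{sec:two} we prove an inequality for the first two letters, and in Section~\ref{sec:gap} we use it to bound the spectral gap of a resampling chain. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:count}.

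\section{Sandpiles, marked edges, and words}\label{sec:words}

For a connected graph $G$, let $\U_\ell$ be the set of connected spanning subgraphs with $\ell$ more edges than a spanning tree. By \eqref{eq:tutte} and \eqref{eq:merino},
\begin{equation}\label{eq:excess}
\sum_\sigma y^{\level(\sigma)}=\sum_{\ell\ge0}|\U_\ell|\,(y-1)^\ell\,.
\end{equation}
On random planar maps, Sun and Wilson \cite{SW} encode the $\ell$th coefficient by words with $\ell$ marked letters. A ratio of coefficients then becomes a probability for a random word, which they control with a reversible resampling chain. One and two marks give the mean and the variance of the level.

Our argument has a similar outline, but we need a different encoding, since our graph is arbitrary and the series \eqref{eq:excess} alternates when $y<1$. We take the base point $y=1$ and expand in a variable $\theta$ with $y=e^{-\delta\theta}$. After multiplication by an explicit factor, the coefficients of the new series count words with positive weights.

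From now on $M$ is loopless and $m\ge2$. Fix parameters $\lambda\ge0$ and $0<\delta<1/m$. A word is read from left to right while a current flat $F$ is updated. Each letter is either a \textit{blank}, which has weight $1-\delta|F|$ and leaves $F$ alone, or a \textit{marked element\/} $e\notin F$, which has weight $\delta$ and replaces $F$ by $F\vee e$. The final flat $F$ contributes a factor $\lambda^{r-\rk F}$, with $0^0=1$.

Only the sequence of flats will matter. A \textit{path\/} of length $k$ from $F$ is a sequence of flats $F=F_0,F_1,\dots,F_k$ with $F_i\in\A(F_{i-1})$. Its weight is the total weight of the words which produce it, namely
\[
\lambda^{r-\rk F_k}\prod_{i=1}^k w(F_{i-1},F_i)\,,
\]
where
\[
w(F,F):=1-\delta|F|\,,\qquad w(F,P):=\delta\,|P\setminus F|\quad\text{for $P\in\C(F)$}\,.
\]
Let $W_k(F)$ be the total weight of the paths of length $k$ from $F$, so that
\begin{equation}\label{eq:rec}
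W_0(F)=\lambda^{r-\rk F}\,,\qquad W_{k+1}(F)=(1-\delta|F|)\,W_k(F)+\delta\sum_{e\notin F}W_k(F\vee e)\,.
\end{equation}

It is useful to regard marking an element as an operator. For a function $\Psi$ on the subsets of $E$, let $(D_e\Psi)(A):=\Psi(A\cup\{e\})$. The $D_e$ commute and satisfy $D_e^2=D_e$. For a real vector $a=(a_0,(a_e)_{e\in E})$ let
\[
L_a:=a_0I-\sum_{e\in E}a_eD_e\,.
\]
Call $\Psi$ \textit{closed\/} if $\Psi(A)$ depends only on the closure of $A$, a property which each $L_a$ preserves. For closed $\Psi$ and a flat $F$, write $\Psi^\sharp(F):=(-1)^{\rk F}\Psi(F)$. Grouping the elements $e$ according to the flat $F\vee e$ gives
\begin{equation}\label{eq:L}
(L_a\Psi)^\sharp(F)=\sum_{\alpha\in\A(F)}a_F(\alpha)\,\Psi^\sharp(\alpha)\,,
\end{equation}
where
\[
a_F(F):=a_0-\sum_{e\in F}a_e\,,\qquad a_F(P):=\sum_{e\in P\setminus F}a_e\quad\text{for $P\in\C(F)$}\,.
\]
The vector $\tau:=(1,\delta,\dots,\delta)$ has $\tau_F(\alpha)=w(F,\alpha)$. Hence, with $\varphi(A):=(-1)^{\rk A}\lambda^{r-\rk A}$,
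\begin{equation}\label{eq:W}
W_k=(L_\tau^k\varphi)^\sharp\,.
\end{equation}

\begin{proposition}\label{prop:expansion}
Let $\theta>0$, $y=e^{-\delta\theta}$ and $p=1-y$. Then
\begin{equation}\label{eq:expansion}
p^r\,T_M\Big(1+\frac\lambda p\,,\,y\Big)=\sum_{k\ge0}e^{-\theta}\frac{\theta^k}{k!}\,W_k(\varnothing)\,.
\end{equation}
\end{proposition}
\begin{proof}
Since the $D_e$ are commuting idempotents,
\[
\sum_{k\ge0}e^{-\theta}\frac{\theta^k}{k!}L_\tau^k=\exp\Big(-\delta\theta\sum_eD_e\Big)=\prod_e\,(I-pD_e)\,.
\]
By \eqref{eq:W}, the right-hand side of \eqref{eq:expansion} is therefore
\[
\sum_{A\subset E}(-p)^{|A|}(-1)^{\rk A}\lambda^{r-\rk A}=p^r\sum_{A\subset E}(\lambda/p)^{r-\rk A}(-p)^{|A|-\rk A}\,,
\]
which is the left-hand side.
\end{proof}

When $\lambda=0$, equation \eqref{eq:expansion} is a rearrangement of \eqref{eq:excess}. It can also be viewed as a discrete-time form of the tree formula of Brydges and Kennedy \cite{BK}.

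\section{Random paths of flats}\label{sec:paths}

In this section and the next two we assume that $\lambda>0$, and we take
\begin{equation}\label{eq:delta}
\delta:=\frac{\min(\lambda,1)}{8m^2}\,.
\end{equation}
Every path now has positive weight. Let $\P_{k,F}$ be the law of a path of length $k$ from $F$ chosen with probability proportional to its weight. Then
\begin{equation}\label{eq:first}
\P_{k,F}[F_1=\alpha]=\frac{w(F,\alpha)\,W_{k-1}(\alpha)}{W_k(F)}\,,
\end{equation}
and given $F_0,\dots,F_i$, the rest of the path has law $\P_{k-i,F_i}$.

A large flat makes each later blank expensive, so the path is unlikely to take a large step while many letters remain.

\begin{lemma}\label{lem:jump}
For every flat $F$, every $k\ge1$, and every $c\ge0$,
\[
\P_{k,F}\big[F_1\ne F\text{ and }|F_1\setminus F|\ge c\big]\le\tfrac12\,e^{-\delta c(k-1)}\,.
\]
In particular $\P_{k,F}[F_1=F]\ge1/2$.
\end{lemma}
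\begin{proof}
We show by induction on $j$ that for every flat $F$ and every $P\in\C(F)$,
\begin{equation}\label{eq:ratio}
\lambda W_j(P)\le(1-\delta m)^{-(r-\rk P)}\,\big(1-\delta|P\setminus F|\big)^j\,W_j(F)\,.
\end{equation}
There is equality when $j=0$. Write $n=|P\setminus F|$ and $\kappa=(1-\delta m)^{-(r-\rk P)}$. If $e\notin P$, then $P\vee e$ covers $F\vee e$. Also $P\cap(F\vee e)=F$, so $(P\vee e)\setminus(F\vee e)$ has at least $n$ elements. Applying the induction hypothesis to each term of \eqref{eq:rec} gives
\[
\lambda W_{j+1}(P)\le\kappa\,(1-\delta n)^j\Big[(1-\delta|P|)\,W_j(F)+(1-\delta m)\,\delta\sum_{e\notin P}W_j(F\vee e)\Big]\,.
\]
Since $1-\delta|P|\le(1-\delta n)(1-\delta|F|)$ and $1-\delta m\le1-\delta n$, the bracket is at most $(1-\delta n)\,W_{j+1}(F)$. This proves \eqref{eq:ratio}.

By \eqref{eq:delta} we have $\kappa\le8/7$, and by \eqref{eq:rec} we have $W_{k-1}(F)\le\frac87W_k(F)$. So \eqref{eq:first} and \eqref{eq:ratio} give
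\[
\P_{k,F}[F_1=P]\le\frac{64}{49}\,\frac{\delta n}{\lambda}\,e^{-\delta n(k-1)}\,.
\]
Sum over the covers with $n\ge c$. Their values of $n$ add up to at most $m$, and $\delta m/\lambda\le1/8$.
\end{proof}

\section{Two marked edges}\label{sec:two}

Marking two elements is a symmetric operation, because $D_eD_f=D_fD_e$. We record it in a symmetric matrix which describes the first two steps of a random path.

Fix a flat $F$ and $k\ge2$. Abbreviate $\A=\A(F)$, $\C=\C(F)$ and $\P=\P_{k,F}$, and let $\pi$ be the law of $F_1$. For $\alpha,\beta\in\A$ define
\begin{equation}\label{eq:S}
S(\alpha,\beta):=\pm\,\frac{w(F,\alpha)\,w(F,\beta)\,W_{k-2}(\alpha\vee\beta)}{W_k(F)}\,,
\end{equation}
where the sign is $-$ if $\alpha=\beta\in\C$, and $+$ otherwise. For $P\in\C$ we have
\[
w(F,F)-w(F,P)=w(P,P)\,,\qquad
\sum_{Q\in\C\,:\,P\vee Q=L}w(F,Q)=w(P,L)\quad\text{for $L\in\C(P)$}\,.
\]
Consequently, for every function $h$ of the first two steps,
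\begin{equation}\label{eq:push}
\sum_{\alpha,\beta}S(\alpha,\beta)\,h(\alpha,\alpha\vee\beta)=\E\big[h(F_1,F_2)\big]\,.
\end{equation}
In particular the row sums of $S$ are given by $\pi$. For functions $g,g'$ on $\A$ we write
\[
\pi(g):=\sum_\alpha\pi(\alpha)g(\alpha)\,,\qquad (Sg)(\alpha):=\sum_\beta S(\alpha,\beta)g(\beta)\,,\qquad S(g,g'):=\sum_\alpha g(\alpha)\,(Sg')(\alpha)\,.
\]

\begin{proposition}\label{prop:two}
For every function $g$ on $\A$, we have $S(g,g)\le\pi(g)^2$.
\end{proposition}

This is an inequality of Hodge index type, related to those which give the log-concavity of the characteristic polynomial \cite{AHK}. The induction below adapts Oppenheim's trickle-down argument \cite{Oppenheim}, as used for log-concave and Lorentzian polynomials in \cite{ALOV,BH}.

\begin{proof}
Define
\[
B_{k,F}(a):=(L_a^2L_\tau^{k-2}\varphi)^\sharp(F)\quad(k\ge2)\,,\qquad
\ell_{k,F}(a):=(L_aL_\tau^{k-1}\varphi)^\sharp(F)\quad(k\ge1)\,.
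\]
Each vector $a$ determines a function $g$ on $\A$ by $a_F(\alpha)=w(F,\alpha)g(\alpha)$, and every $g$ arises in this way. For $P\in\C$ and $L\in\C(P)$ we have
\[
a_P(P)=a_F(F)-a_F(P)\,,\qquad a_P(L)=\sum_{Q\in\C\,:\,P\vee Q=L}a_F(Q)\,.
\]
So \eqref{eq:L} and \eqref{eq:W} give
\begin{equation}\label{eq:row}
w(F,\alpha)\,\ell_{k-1,\alpha}(a)=W_k(F)\,(Sg)(\alpha)\qquad\text{for $\alpha\in\A$}\,.
\end{equation}
By \eqref{eq:L} again, $B_{k,F}(a)=W_k(F)\,S(g,g)$ and $\ell_{k,F}(a)=W_k(F)\,\pi(g)$. The proposition is thus equivalent to
\begin{equation}\label{eq:claim}
B_{k,F}(a)\le\frac{\ell_{k,F}(a)^2}{W_k(F)}\qquad\text{for all $a$}\,.
\end{equation}
We prove it for all flats simultaneously, by induction on $k$. Since $S(1,1)=1$ and $S(1,g)=\pi(g)$, it is enough to show that $S(g,g)\le0$ whenever $\pi(g)=0$.

When $k=2$, the formula for $W_0$ gives
\[
\lambda^{\rk F-r}\,W_2(F)\,S(g,g)=\Big(a_F(F)+\frac1\lambda\sum_{P\in\C}a_F(P)\Big)^2-\Big(\frac1\lambda+\frac1{\lambda^2}\Big)\sum_{P\in\C}a_F(P)^2\,.
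\]
Hence $S$ is not positive definite on any plane. If $\pi(g)=0$ and $S(g,g)>0$, then $1$ and $g$ would span such a plane.

Now let $k\ge3$. The operators commute, so we may apply \eqref{eq:L} to one factor $L_\tau$ first. Using the induction hypothesis \eqref{eq:claim} at each $\alpha\in\A$, and then \eqref{eq:row} and \eqref{eq:first},
\[
B_{k,F}(a)=\sum_{\alpha}w(F,\alpha)\,B_{k-1,\alpha}(a)
\le\sum_{\alpha}w(F,\alpha)\,\frac{\ell_{k-1,\alpha}(a)^2}{W_{k-1}(\alpha)}
=W_k(F)\sum_\alpha\frac{(Sg)(\alpha)^2}{\pi(\alpha)}\,.
\]
The matrix $K(\alpha,\beta):=S(\alpha,\beta)/\pi(\alpha)$ is self-adjoint in $L^2(\pi)$, and we have just shown that $\langle g,Kg\rangle_\pi\le\langle Kg,Kg\rangle_\pi$ for all $g$. Therefore $K$ has no eigenvalue in $(0,1)$. Its off-diagonal entries are positive and $K1=1$. By the Perron--Frobenius theorem, applied to $K$ plus a large multiple of the identity, $1$ is the largest eigenvalue of $K$ and is simple. All the other eigenvalues are therefore nonpositive, as required.
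\end{proof}

\begin{remark}
As in \cite{SW}, two marks control the variance of the level. Taking $a=(1,0,\dots,0)$ in \eqref{eq:claim} shows that $W_k(\varnothing)$ is log-concave in $k$, so its exponential generating function is log-concave in $\theta$. By \eqref{eq:expansion} and a limit $\lambda\to0$, the function $t\mapsto(1-e^{-t})^r\,T_G(1,e^{-t})$ is log-concave. For a recurrent sandpile chosen with weight $y^{\level(\sigma)}$, where $0<y<1$, this says that $\Var[\level(\sigma)]\le ry/(1-y)^2$. We will need the full strength of Proposition~\ref{prop:two}.
\end{remark}

\section{Resampling a random path}\label{sec:gap}

The \textit{resampling chain\/} acts on paths of length $N$ from $\varnothing$. At each step it picks $i\in\{1,\dots,N\}$ uniformly and redraws $F_i$ from its conditional law under $\P_{N,\varnothing}$ given the other flats. This law is explicit. For $i<N$ it is proportional to $w(F_{i-1},\alpha)\,w(\alpha,F_{i+1})$, and for $i=N$ it is proportional to $w(F_{N-1},\alpha)\,\lambda^{r-\rk\alpha}$. There are at most $m+1$ candidates $\alpha$, and they can be listed with polynomially many rank queries. Chains which resample one member of a flag have been studied, for other weights, by Leake, Lindberg and Oveis Gharan \cite{LLO}.

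\begin{theorem}\label{thm:gap}
For every loopless matroid and every $\lambda>0$, the spectral gap of the resampling chain is at least $\frac14e^{-24}\,N^{-9-12\log N}$.
\end{theorem}

To prove Theorem~\ref{thm:gap} we reveal the path one step at a time, as in the martingale method of Lu and Yau \cite{LY}, and compare the variance gained at consecutive steps. Suppose that a function of the path is hardly affected by exchanging two consecutive letters. Then the effect of a letter at time $i$ can be imitated by the same letter at time $i+1$, so the two steps should contribute about the same variance. The comparison is repeated $N$ times, so we cannot afford to lose even a constant factor in it.

If $S$ were a probability distribution, Proposition~\ref{prop:two} would give a comparison with no loss. The negative entries of $S$ cause a loss of order $\delta|P\setminus F|$ from each cover $P$. This is acceptable for small covers. Large covers are rare by Lemma~\ref{lem:jump}, and we will see that this creates enough slack in Proposition~\ref{prop:two} to pay for them. The precise statement is as follows.

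\begin{lemma}\label{lem:step}
Let $2\le k\le N$, and put
\[
b:=1+2\log N\,,\qquad \eta_k:=\frac{6b}k+\frac{24}N\,.
\]
For every flat $F$ and every function $h=h(F_1,F_2)$, under $\P_{k,F}$,
\begin{equation}\label{eq:step}
\sqrt{\Var\E[h\,|\,F_1]}\le\sqrt{(1+\eta_k)\,\E\Var[h\,|\,F_1]}+2\sqrt{\E\Var[h\,|\,F_2]}\,.
\end{equation}
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{sec:two}. Define
\[
g(F_1):=\E[h\,|\,F_1]-\E[h]\,,\qquad
\Delta(F_1,F_2):=h-\E[h\,|\,F_1]\,,\qquad
\chi(F_1,F_2):=h-\E[h\,|\,F_2]\,,
\]
and let $v$, $v'$ and $d$ be the second moments of $g$, $\Delta$ and $\chi$. We must show that $\sqrt v\le\sqrt{(1+\eta_k)v'}+2\sqrt d$, and we may assume $v>0$. Since $\pi(g)=0$, Proposition~\ref{prop:two} gives
\[
q:=-S(g,g)\ge0\,.
\]

\medskip\noindent\textit{Exchanging the two letters.}
The function $g+\Delta-\chi=\E[h\,|\,F_2]-\E[h]$ depends only on $F_2$. Hence for $\alpha,\beta\in\A$ and $\gamma=\alpha\vee\beta$,
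\[
g(\alpha)-g(\beta)=\Delta(\beta,\gamma)-\Delta(\alpha,\gamma)+\chi(\alpha,\gamma)-\chi(\beta,\gamma)\,.
\]
Multiply by $S(\alpha,\beta)g(\alpha)$ and sum over $\alpha$ and $\beta$. The left-hand side becomes $v+q$. By \eqref{eq:push}, the term with $\Delta(\alpha,\gamma)$ contributes $-\E[g\Delta]=0$. Using the symmetry of $S$ in the other terms, we get
\begin{equation}\label{eq:exchange}
v+q=\sum_{\alpha,\beta}S(\alpha,\beta)\,g(\beta)\,\Delta(\alpha,\alpha\vee\beta)
+\sum_{\alpha\ne\beta}S(\alpha,\beta)\,\big(g(\alpha)-g(\beta)\big)\,\chi(\alpha,\alpha\vee\beta)\,.
\end{equation}

\medskip\noindent\textit{Removing the negative entries.}
For $P\in\C$ let
\begin{equation}\label{eq:rho}
\rho_P:=\frac{w(F,P)}{w(F,F)}\le\frac87\,\delta|P\setminus F|\le\frac17\,,
\end{equation}
so that $S(P,P)=-\rho_PS(P,F)$. The pairs $(P,P)$ and $(P,F)$ describe the same two steps, namely $F_1=F_2=P$, and we merge them. Set
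\[
\widetilde S(P,P):=0\,,\qquad \widetilde S(P,F):=(1-\rho_P)\,S(P,F)\,,\qquad
\widetilde g(P,F):=\frac{g(F)-\rho_P\,g(P)}{1-\rho_P}\,.
\]
For all remaining pairs let $\widetilde S(\alpha,\beta):=S(\alpha,\beta)$, and except at the pairs $(P,F)$ let $\widetilde g(\alpha,\beta):=g(\beta)$. Then $\widetilde S$ is a probability distribution, and \eqref{eq:push} also holds for $\widetilde S$.

The first sum in \eqref{eq:exchange} equals $\sum\widetilde S(\alpha,\beta)\,\widetilde g(\alpha,\beta)\,\Delta(\alpha,\alpha\vee\beta)$. Put $u:=g-g(F)$. We have $\sum S(\alpha,\beta)g(\beta)^2=v$ and
\[
\frac{(g(F)-\rho_Pg(P))^2}{1-\rho_P}-g(F)^2+\rho_P\,g(P)^2=\frac{\rho_P\,u(P)^2}{1-\rho_P}\,.
\]
It follows that
\[
\sum_{\alpha,\beta}\widetilde S(\alpha,\beta)\,\widetilde g(\alpha,\beta)^2=v+R\,,\qquad\text{where}\quad
R:=\sum_{P\in\C}\frac{|S(P,P)|}{1-\rho_P}\,u(P)^2\,.
\]
By Cauchy--Schwarz, the first sum in \eqref{eq:exchange} is at most $\sqrt{(v+R)v'}$.

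In the second sum, the entries of $S$ are positive and at most $2\widetilde S$. Therefore
\[
\sum_{\alpha\ne\beta}S(\alpha,\beta)\,\chi(\alpha,\alpha\vee\beta)^2\le2d\,,\qquad\text{while}\qquad
\sum_{\alpha\ne\beta}S(\alpha,\beta)\big(g(\alpha)-g(\beta)\big)^2=2(v+q)\,.
\]
Another application of Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
v+q\le\sqrt{(v+R)\,v'}+2\sqrt{(v+q)\,d}\,.
\end{equation}

It remains to show that
\begin{equation}\label{eq:R}
R\le2q+\eta_kv\,.
\end{equation}
Indeed, \eqref{eq:R} gives $v+R\le(1+\eta_k)(v+2q)\le(1+\eta_k)(v+q)^2/v$. Substituting this in \eqref{eq:cs} and multiplying by $\sqrt v/(v+q)$ yields \eqref{eq:step}.

\medskip\noindent\textit{Small covers.}
Call $P\in\C$ \textit{large\/} if $\delta|P\setminus F|>b/k$, and \textit{small\/} otherwise. Let $\Hv$ be the set of large covers. Lemma~\ref{lem:jump} gives $\pi(F)\ge1/2$, so $g(F)^2\le2v$ and
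\[
\Gamma:=\pi(u^2)=v+g(F)^2\le3v\,.
\]
Since $(1-\rho_P)S(P,F)=\P[F_1=F_2=P]\le\pi(P)$, we see from \eqref{eq:rho} that
\[
\frac{|S(P,P)|}{1-\rho_P}\le\frac{\rho_P\,\pi(P)}{(1-\rho_P)^2}\le2\,\delta|P\setminus F|\,\pi(P)\,.
\]
Thus the small covers contribute at most $2b\Gamma/k\le6bv/k$ to $R$.

\medskip\noindent\textit{Large covers.}
Suppose $\Hv$ is nonempty, and let $c:=b/(\delta k)$. Then $c<m$, so
\[
\delta c\,(k-2)=b-2\delta c\ge b-1=2\log N\,.
\]
Lemma~\ref{lem:jump} gives $\pi(\Hv)\le N^{-2}$. If $P\in\Hv$ and $Q\in\C\setminus\{P\}$, then $|(P\vee Q)\setminus Q|\ge|P\setminus F|\ge c$. So the same lemma, applied to $\P_{k-1,Q}$, gives
\[
\sum_{P\in\Hv\setminus\{Q\}}S(Q,P)\le\P\big[F_1=Q,\ |F_2\setminus Q|\ge c\big]\le N^{-2}\,\pi(Q)\qquad\text{for $Q\in\C$}\,.
\]
We also have $\sum_{Q\in\C\setminus\{P\}}S(P,Q)\le\pi(P)$ for $P\in\C$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cross}
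\sum_{P\in\Hv}\ \sum_{Q\in\C\setminus\{P\}}S(P,Q)\,|u(P)|\,|u(Q)|\le\frac\Gamma N\,,\qquad
\pi(|u|)\sum_{P\in\Hv}\pi(P)\,|u(P)|\le\frac\Gamma N\,.
\end{equation}

The bilinear form $\Q(u_1,u_2):=\pi(u_1)\pi(u_2)-S(u_1,u_2)$ is positive semidefinite by Proposition~\ref{prop:two}. It vanishes when either argument is constant, so $\Q(u,u)=q$. Recall that $u(F)=0$, and write $u=u'+u''$, with $u'$ supported on the small covers and $u''$ on the large ones. Dropping the term $\Q(u',u')\ge0$ and using \eqref{eq:cross},
\[
q\ge\Q(u'',\,u''+2u')\ge\sum_{P\in\Hv}|S(P,P)|\,u(P)^2-\frac{4\Gamma}N\,.
\]
As $1/(1-\rho_P)\le2$, the large covers contribute at most $2q+24v/N$ to $R$. This proves \eqref{eq:R}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $f$ be a function of the path. Under $\P_{N,\varnothing}$ define
\[
f_i:=\E[f\,|\,F_0,\dots,F_i]\,,\qquad V_i:=\E\big[(f_i-f_{i-1})^2\big]\,,\qquad
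\mathcal D_i:=\E\Var\big[f\,\big|\,F_j,\ j\ne i\big]\,.
\]
Then $\Var f=\sum_{i=1}^NV_i$ and $V_N=\mathcal D_N$. The Dirichlet form of the resampling chain is $\frac1N\sum_{i=1}^N\mathcal D_i$.

Let $1\le i<N$ and $\bar f:=\E[f\,|\,F_j,\ j\ne i]$. By the Markov property of the path, $\E[\bar f\,|\,F_0,\dots,F_{i+1}]$ does not depend on $F_i$. Its difference from $f_{i+1}$ is a conditional expectation of $f-\bar f$, so Jensen's inequality gives
\[
\E\Var\big[f_{i+1}\,\big|\,F_0,\dots,F_{i-1},F_{i+1}\big]\le\E\big[(f-\bar f)^2\big]=\mathcal D_i\,.
\]
Now condition on $F_0,\dots,F_{i-1}$, and apply Lemma~\ref{lem:step} to $h=f_{i+1}$ with $F=F_{i-1}$ and $k=N-i+1$. Taking $L^2$ norms over the conditioning and using the triangle inequality, we find
\[
\sqrt{V_i}\le\sqrt{1+\eta_{N-i+1}}\,\sqrt{V_{i+1}}+2\sqrt{\mathcal D_i}\,.
\]
Iterating, $\sqrt{V_i}\le2\sqrt\Lambda\,\sum_{j\ge i}\sqrt{\mathcal D_j}$, where
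\[
\Lambda:=\prod_{k=2}^N(1+\eta_k)\le\exp(6b\log N+24)=e^{24}\,N^{6+12\log N}\,.
\]
Hence $\Var f\le4\Lambda N^2\sum_j\mathcal D_j$, and the gap is at least $1/(4\Lambda N^3)$.
\end{proof}

\begin{remark}\label{rem:loss}
The only loss which is not polynomial is the product $\Lambda$. One logarithm in $\log\Lambda$ comes from the threshold $b$, which is needed to make large covers rare, and the other comes from summing $1/k$. We do not know whether the true gap of this chain is always at least an inverse polynomial.
\end{remark}

\section{Approximate counting}\label{sec:count}

As in \cite{SW}, a ratio of coefficients is the probability of a simple event for a random word. Here the event is that the first letter is a blank.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement about $T_M(y,x)$ follows by duality, since a rank oracle for $M$ gives one for $M^*$. We may remove the loops of $M$, and we assume that at least two elements remain, the other cases being trivial. If $\eps<2^{-m}$ we evaluate \eqref{eq:tutte} directly, so assume $\eps\ge2^{-m}$. Implicit constants may depend on the given $x$ and $y$.

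We first move off the boundary of the strip. For $0\le y'\le1$,
\[
0\le T_M(x,y')-T_M(x,0)\le y'\,T_M(x,1)\le y'\,2^mx^r\le y'\,2^m\,T_M(x,0)\,.
\]
So if $y=0$ we may replace $y$ by $\eps2^{-m}/10$, at the cost of a relative error $\eps/10$. In all cases we now have $\log(1/y)=O(m)$, and $p:=1-y$ is bounded away from $0$. Put
\[
\hat x:=\max\big(x,\,1+\tfrac1m\big)\,,\qquad\lambda:=p\,(\hat x-1)\,,\qquad\zeta:=\frac{x-1}{\hat x-1}\in[0,1]\,.
\]
Define $\delta$ by \eqref{eq:delta}, and let $\theta:=\log(1/y)/\delta$, which is $O(m^4)$. Write
\[
\nu_k:=e^{-\theta}\frac{\theta^k}{k!}\,,\qquad W_k:=W_k(\varnothing)\,,\qquad
s_k:=\P_{k,\varnothing}[F_1=\varnothing]\,,\qquad z_k:=\E_{k,\varnothing}\big[\zeta^{\,r-\rk F_k}\big]\,.
\]
Apply Proposition~\ref{prop:expansion} with the parameters $\zeta\lambda$ and $\lambda$, keeping the same $\delta$. This gives
\begin{equation}\label{eq:Z}
Z:=p^r\,T_M(x,y)=\sum_{k\ge0}\nu_kW_kz_k\,,\qquad
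\sum_{k\ge0}\nu_kW_k=p^r\,T_M(\hat x,y)\le(\hat x/x)^rZ\le3Z\,.
\end{equation}
By \eqref{eq:first} and Lemma~\ref{lem:jump},
\begin{equation}\label{eq:product}
W_k=\frac{\lambda^r}{s_1\cdots s_k}\,,\qquad \tfrac12\le s_k\le1\,.
\end{equation}
In particular $W_k\le\lambda^r2^k$, so
\[
\sum_{k>N}\nu_kW_k\le\lambda^r\,2^{-N}\sum_{k\ge0}\nu_k4^k=\lambda^r\,2^{-N}e^{3\theta}\,.
\]
Since $Z\ge p^r$, we can choose $N=O(m^4)$ for which the terms with $k>N$ contribute at most $\eps Z/10$ to $Z$.

Let $\xi:=\eps/(100N)$. For each $1\le k\le N$, run the resampling chain for paths of length $k$, starting from the constant path. By Lemma~\ref{lem:jump}, this path has stationary probability at least $2^{-k}$. The transition operator is an average of orthogonal projections, so its eigenvalues are nonnegative. After $n$ steps the total variation distance from $\P_{k,\varnothing}$ is therefore at most $2^{k/2}e^{-n\cdot\mathrm{gap}}$ (see \cite[Chapter~12]{LP}). By Theorem~\ref{thm:gap}, $m^{O(\log m)}$ steps make this distance at most $\xi/2$. By Hoeffding's inequality, $O(\xi^{-2}\log N)$ independent runs for each $k$ then estimate all of $s_1,\dots,s_N$ and $z_1,\dots,z_N$ to within $\xi$, with probability at least $9/10$. The value $z_0=\zeta^r$ is known.

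Substitute these estimates in \eqref{eq:product} and in the terms $k\le N$ of \eqref{eq:Z}. Each $W_k$ has relative error at most $(1-2\xi)^{-N}-1\le\eps/40$. By the second part of \eqref{eq:Z}, the errors in the $z_k$ add at most $6\xi Z\le\eps Z/10$. Together with the truncation and the possible change in $y$, the relative error is less than $\eps/2$. This leaves room to carry out the arithmetic and the random choices with polynomially many bits. Dividing by $p^r$ gives the required approximation in time $m^{O(\log m)}\eps^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The numbers in the first item are $T_G(2,0)$, $T_G(0,2)$ and $T_G(1,0)$.

The characteristic polynomial of $M$ is $\sum_A(-1)^{|A|}t^{\,r-\rk A}$. For $1\le k\le r$, let $M_k$ be the truncation of $M$ with rank function $\min(\rk,k)$, and put
\[
\mu_k:=T_{M_k}(1,0)=(-1)^k\sum_{\rk A\ge k}(-1)^{|A|}\,,\qquad\mu_{r+1}:=0\,.
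\]
The coefficient of $t^{r-k}$ is $(-1)^k(\mu_k+\mu_{k+1})$, and Theorem~\ref{thm:main} approximates each of the nonnegative numbers $\mu_k$. The leading coefficient is $1$, or $0$ if $M$ has a loop.

For a central arrangement the number of regions is $T_M(2,0)$, and ranks are computed by Gaussian elimination. An affine arrangement has half as many regions as its cone, which is central and has $m+1$ hyperplanes.

For sampling, let $e=uv$ be an edge of a loopless graph $G$. Each acyclic orientation of $G-e$ extends to $G$ in one or two ways. Those which extend in two ways correspond to the acyclic orientations of $G/e$. So a uniform acyclic orientation of $G$ is obtained as follows. With probability $T_{G-e}(2,0)/T_G(2,0)$, take a uniform acyclic orientation of $G-e$, and direct $e$ from $u$ to $v$ unless that creates a cycle, in which case reverse it. Otherwise, take a uniform acyclic orientation of $G/e$ and direct $e$ from $v$ to $u$. (If $G/e$ has a loop, the first option has probability $1$.) The recursion has depth at most $m$. It suffices to estimate each probability to within $\eps/(2m)$ with failure probability $\eps/(2m)$, which can be done by taking medians of independent runs of the algorithm in Theorem~\ref{thm:main}.
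\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ALO} D.~Abdolazimi, K.~Lindberg, and S.~Oveis Gharan. On optimization and counting of non-broken bases of matroids. In \textit{APPROX/RANDOM}, 2023.

\bibitem{AHK} K.~Adiprasito, J.~Huh, and E.~Katz. Hodge theory for combinatorial geometries. \textit{Ann.\ of Math.}\ 188, 2018.

\bibitem{AFW} N.~Alon, A.~Frieze, and D.~Welsh. Polynomial time randomized approximation schemes for Tutte--Gr\"othendieck invariants: the dense case. \textit{Random Structures Algorithms} 6, 1995.

\bibitem{ALOV} N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. \textit{Ann.\ of Math.}\ 199, 2024.

\bibitem{BC} F.~Bencs and P.~Csikv\'ari. Evaluations of Tutte polynomials of regular graphs. \textit{J.\ Combin.\ Theory Ser.\ B} 157, 2022. arXiv:2105.06798.

\bibitem{Bordewich} M.~Bordewich. Approximating the number of acyclic orientations for a class of sparse graphs. \textit{Combin.\ Probab.\ Comput.}\ 13, 2004.

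\bibitem{BH} P.~Br\"and\'en and J.~Huh. Lorentzian polynomials. \textit{Ann.\ of Math.}\ 192, 2020.

\bibitem{BK} D.~C. Brydges and T.~Kennedy. Mayer expansions and the Hamilton--Jacobi equation. \textit{J.\ Statist.\ Phys.}\ 48, 1987.

\bibitem{BO} T.~Brylawski and J.~Oxley. The Tutte polynomial and its applications. In \textit{Matroid Applications}, Cambridge University Press, 1992.

\bibitem{GJ08} L.~A. Goldberg and M.~Jerrum. Inapproximability of the Tutte polynomial. \textit{Inform.\ and Comput.}\ 206, 2008.

\bibitem{GJ14} L.~A. Goldberg and M.~Jerrum. The complexity of computing the sign of the Tutte polynomial. \textit{SIAM J.\ Comput.}\ 43, 2014.

\bibitem{JVW} F.~Jaeger, D.~L. Vertigan, and D.~J.~A. Welsh. On the computational complexity of the Jones and Tutte polynomials. \textit{Math.\ Proc.\ Cambridge Philos.\ Soc.}\ 108, 1990.

\bibitem{JS} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \textit{SIAM J.\ Comput.}\ 22, 1993.

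\bibitem{LLO} J.~Leake, K.~Lindberg, and S.~Oveis Gharan. Optimal trickle-down theorems for path complexes via $\mathcal C$-Lorentzian polynomials with applications to sampling and log-concave sequences. 2025.

\bibitem{LP} D.~A. Levin and Y.~Peres. \textit{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

\bibitem{LY} S.~L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \textit{Comm.\ Math.\ Phys.}\ 156, 1993.

\bibitem{Merino} C.~Merino L\'opez. Chip firing and the Tutte polynomial. \textit{Ann.\ Comb.}\ 1, 1997.

\bibitem{Oppenheim} I.~Oppenheim. Local spectral expansion approach to high dimensional expanders, Part I: descent of spectral gaps. \textit{Discrete Comput.\ Geom.}\ 59, 2018.

\bibitem{PR} V.~Patel and G.~Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \textit{SIAM J.\ Comput.}\ 46, 2017.

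\bibitem{SW} X.~Sun and D.~B. Wilson. Sandpiles and unicycles on random planar maps. \textit{Electron.\ Commun.\ Probab.}\ 21, 2016.

\bibitem{Welsh} D.~J.~A. Welsh. \textit{Complexity: Knots, Colourings and Counting}. Cambridge University Press, 1993.

\end{thebibliography}

\end{document}
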